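\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ls}{\lesssim}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Sharp threshold and sharp profile condition for the\\ Gevrey stability of Prandtl shear flows}
\author{Claude}
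\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider time-dependent shear flows of Prandtl type for the two-dimensional Navier--Stokes equations with viscosity $\nu$ and no-slip condition. If the boundary layer profile is concave, we prove stability, on a time interval independent of $\nu$, under perturbations of size $O(\nu^{1/2})$ that are Gevrey $3/2$ in $x$ and $L^2$ in $y$. No quantitative form of concavity is required. This answers a question of Chen, Wu and Zhang. We show that the power $1/2$ is optimal for this stability estimate. We also show that concavity is necessary: without it, the estimate fails in every non-analytic Gevrey class, however small the perturbation is.
\end{abstract}

\section{Introduction}

Let $\Omega=\mathbb{T}\times\R_+$, and consider the Navier--Stokes equations
\begin{equation}\label{NS}
\pa_tu^\nu+u^\nu\cdot\na u^\nu+\na p^\nu-\nu\Delta u^\nu=f^\nu,\qquad \operatorname{div}u^\nu=0,\qquad u^\nu|_{y=0}=0 .
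\end{equation}
For small $\nu$, Prandtl's theory describes $u^\nu$ as an Euler flow corrected in a layer of thickness $\sqrt\nu$. The description is valid for analytic data \cite{SC} and for vorticity initially supported away from the wall \cite{Mae}. How much regularity it really needs can be tested on the shear flows
\begin{equation}\label{shear}
\Big(U^E(t,y)-U^E(t,0)+U^P\big(t,\tfrac{y}{\sqrt\nu}\big),\,0\Big).
\end{equation}

Two instabilities limit what one can prove. If $U^P$ has a growing mode for the Rayleigh equation, a frequency $n\approx\nu^{-1/2}$ in $x$ grows at a rate of order $n$. This is the mechanism of Grenier \cite{Gre}; see also \cite{GN,BG}. Concave profiles have no such mode, but they carry Tollmien--Schlichting waves, constructed by Grenier, Guo and Nguyen \cite{GGN}. These grow at a rate of order $n^{2/3}$ for $n\approx\nu^{-3/8}$. One is thus led to perturbations whose Fourier coefficients decay like $e^{-K|n|^\gamma}$ with $\gamma\ge\frac23$.

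G\'erard-Varet, Maekawa and Masmoudi \cite{GMM} proved the first stability theorem with $\gamma<1$. They assume a quantitative concavity condition of the type $-M\pa_Y^2U^P\ge(\pa_YU^P)^2$, and perturbations of size $\nu^{\frac12+\frac{2(1-\gamma)}{\gamma}}$. They reach $\gamma=\frac79$ for time-dependent profiles and $\gamma=\frac57$ for steady ones. For steady profiles that are strictly concave up to the wall they reach $\gamma=\frac23$, and the size is then $\nu^{3/2}$.

Two improvements followed. For steady, strictly concave profiles and $H^1$ data in $y$, Chen, Wu and Zhang \cite{CWZ} lowered the power of $\nu$, to any number larger than $\frac98$ when $\gamma=\frac23$. In the remarks after their main theorem they ask whether $\frac12$ can be reached. In \cite{GMM2}, the authors of \cite{GMM} obtained $\gamma=\frac23$ for concave expansions that may depend on $t$ and $x$. There the perturbations have size $\nu^{9/4}$ and conormal Gevrey regularity in $y$, and a structural condition relates the third derivative of the profile to the second.

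For shear flows, we determine here both the admissible power of $\nu$ and the admissible shapes of the profile. The power is $\frac12$ for every $\gamma\in[\frac23,1]$. For $\gamma<1$, the admissible profiles are the concave ones.

\section{Statement of the results}

We write $U=U^P$, $U_\infty(t)=U^E(t,0)$ and $\br{z}=\max(1,|z|)$. Throughout, we assume that for some $T,C_*>0$ and all $t\in[0,T]$, $y,Y>0$,
\begin{equation}\tag{A}\label{A}
\begin{gathered}
U(t,0)=0,\qquad \lim_{Y\to\infty}U(t,Y)=U_\infty(t)\ge C_*^{-1},\\
\br{Y}^8|\pa_Y^2U|+\min(Y,1)|\pa_Y^3U|+\|U^E(t)\|_{W^{2,\infty}}\le C_*,\\
|\pa_tU|+|Y\pa_t\pa_YU|+|\pa_tU^E|+\sqrt t\,\big(|\pa_t\pa_YU|+|Y\pa_t\pa_Y^2U|+|\pa_t\pa_yU^E|\big)\le C_* .
\end{gathered}
\end{equation}
These conditions impose neither monotonicity nor concavity. Set
\[
V(t,Y)=U(t,Y)+E(t,Y),\qquad E(t,Y)=U^E(t,\sqrt\nu Y)-U^E(t,0),\qquad V^\nu(t,y)=V(t,y/\sqrt\nu).
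\]
As in \cite{GMM}, the force in \eqref{NS} is the one for which \eqref{shear} is an exact solution. The perturbation $u=u^\nu-V^\nu\mathbf e_1$ then solves
\begin{equation}\label{pert}
\pa_tu+\PP\big(-\nu\Delta u+V^\nu\pa_xu+u_2\pa_yV^\nu\mathbf e_1+u\cdot\na u\big)=0,\qquad u|_{y=0}=0,\qquad u|_{t=0}=a,
\end{equation}
where $\PP$ is the Leray projection onto $L^2_\sigma(\Omega)$. By \emph{the solution} we mean the unique one in $C([0,T];L^2_\sigma)\cap L^2(0,T;H^1_0)$. With $\mathcal P_n$ the projection on the $n$-th Fourier mode in $x$, let
\[
\|a\|_{\gamma,K}=\sup_{n\in\mathbb Z}e^{K|n|^\gamma}\|\mathcal P_na\|_{L^2(\Omega)} .
\]

\begin{thm}[Stability]\label{thm.main}
Assume \eqref{A}, and that $U(t,\cdot)$ is concave for each $t\in[0,T]$. Let $\gamma\in[\frac23,1]$ and $0<K'<K$. There is $C>0$, and for every $M>0$ there is $T'\in(0,T]$, with the following property. If $0<\nu\le1$, $a\in L^2_\sigma(\Omega)$ and
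\[
\|a\|_{\gamma,K}\le M\nu^{\frac12},
\]
then the solution of \eqref{pert} satisfies
\begin{equation}\label{main}
\sup_{0<t\le T'}\Big(\|u(t)\|_{\gamma,K'}+(\nu t)^{\frac14}\|u(t)\|_{L^\infty}+(\nu t)^{\frac12}\|\na u(t)\|_{L^2}\Big)\le C\|a\|_{\gamma,K}.
\end{equation}
\end{thm}

\begin{thm}[The size is optimal]\label{thm.size}
Assume \eqref{A}. Let $\gamma\in(0,1]$, $K,C>0$ and $T'\in(0,T]$. There is $M>0$ such that, for every sufficiently small $\nu$, some datum with $\|a\|_{\gamma,K}\le M\nu^{1/2}$ gives
\[
\sup_{0<t\le T'}\big(\|u(t)\|_{L^2}+\|\pa_x^2u(t)\|_{L^2}\big)>C\|a\|_{\gamma,K}.
\]
In particular, if $M_\nu\to\infty$, then \eqref{main} cannot hold with $C,T',K'>0$ independent of $\nu$ for all data of size $M_\nu\nu^{1/2}$.
\end{thm}

\begin{thm}[Concavity is necessary]\label{thm.shape}
Assume \eqref{A}, and that $U(0,\cdot)$ is not concave. Let $\gamma\in(0,1)$, $K,C>0$ and $T'\in(0,T]$. There is a sequence $\nu\to0$ such that, for each of its terms, there are data with arbitrarily small $\|a\|_{\gamma,K}$ and
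\[
\sup_{0<t\le T'}\|u(t)\|_{L^2}>C\|a\|_{\gamma,K}.
\]
\end{thm}

Thus, for a steady flow satisfying \eqref{A} and for $\gamma\in[\frac23,1)$, the conclusion of Theorem \ref{thm.main} holds if and only if $U$ is concave.

\begin{rem}
(i) In Theorem \ref{thm.main}, $\pa_Y^2U$ may vanish on intervals, and $U$ may be constant for large $Y$. On the other hand, \eqref{A} asks for one more derivative in the normal variable, and for faster decay, than the hypotheses of \cite{GMM}. Unlike \cite{GMM2}, we treat only shear flows.

(ii) The theorem applies to unforced solutions. Let $U^E\equiv1$, and let $U$ solve the heat equation with $U(t,0)=0$ from a concave datum $U_0$. Suppose that $U_0(0)=0$, $U_0(\infty)=1$, and that $\br Y^8|U_0''|+\br Y|U_0'''|$ is bounded. Then $\pa_tU=\pa_Y^2U$ is the Dirichlet heat evolution of $U_0''$, and the explicit kernel gives concavity and \eqref{A}. The weights $\min(Y,1)$ and $\sqrt t$ in \eqref{A} allow for $U_0''(0)\ne0$.

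(iii) As observed in \cite{GMM}, the exponent $\frac23$ cannot be lowered in general. Indeed, \eqref{main} bounds the linear amplification of the mode $n$ by $Ce^{K|n|^\gamma}$, and for $\gamma<\frac23$ this contradicts the modes of \cite{GGN} recalled above, for instance when $U=1-e^{-Y}$ and $U^E=1$.

(iv) Theorem \ref{thm.size} concerns estimates that propagate regularity in $x$. We do not decide whether larger perturbations stay small in $L^2$ alone.
\end{rem}

The main step is the resolvent estimate of Proposition \ref{prop.res}. It measures the solution in a weighted $H^1$ norm, and the force in a norm that treats an $H^1$ part and an $L^2$ part differently. In these norms the loss relative to an energy estimate is only $|n|^{1/6}$ at times of order one. At the worst frequency $n\approx\nu^{-1/2}$, this is exactly what data of size $\nu^{1/2}$ can afford. The roughness of the data in $y$ is compensated by letting the Gevrey radius decrease like $t^{1/4}$.

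Several tools are borrowed. Concavity enters through the identities of Rayleigh and Fj\o rtoft \cite{DR}, as in \cite{GMM}. The splitting into a slip solution and a boundary corrector comes from \cite{CLWZ,CWZ,GMM2}. Freezing the profile on short time intervals is done in \cite{GMM}. We apply it to space-time estimates, as is done for monotone flows in a channel; see \cite{CLWZ,CWeZ,LSZ} for that setting. Theorem \ref{thm.shape} combines Grenier's mechanism with Tollmien's criterion \cite{Tol}, according to which an inflection point makes a boundary layer profile inviscidly unstable. We need this criterion without monotonicity or nondegeneracy assumptions, so we prove it in the appendix. The Nyquist argument used there goes back to \cite{RS,BM}; see \cite{Lin} for other rigorous instability criteria and \cite{CHT} for instabilities attached to a critical point of the profile.

Section \ref{sec.form} fixes the notation. Sections \ref{sec.res} and \ref{sec.time} treat the linearized problem for frozen and for time-dependent profiles. Theorem \ref{thm.main} is proved in Section \ref{sec.nl}, and Theorems \ref{thm.size} and \ref{thm.shape} in Section \ref{sec.opt}.

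\section{Formulation in Fourier series}\label{sec.form}

We write $u=\nu^{1/4}\sum_nv_n(t,Y)e^{inx}$ with $Y=y/\sqrt\nu$. A prime denotes $\pa_Y$, and $\|\cdot\|$ is the norm of $L^2(\R_+,\mathrm dY)$. Thus $\|\mathcal P_nu\|_{L^2(\Omega)}=\sqrt{2\pi\nu}\,\|v_n\|$. In Sections \ref{sec.form}--\ref{sec.nl}, on the mode $n$ we use
\[
\alpha=n\sqrt\nu,\qquad \na=(i\alpha,\pa_Y),\qquad\Delta=\pa_Y^2-\alpha^2,\qquad\curl f=f_1'-i\alpha f_2 .
\]
Let $\PP$ now be the orthogonal projection onto $\mathcal H_\alpha=\{v\in L^2(\R_+)^2:\na\cdot v=0,\ v_2(0)=0\}$, and let $\St=-\PP\Delta$ be the Stokes operator with no-slip condition. Equation \eqref{pert} becomes
\begin{gather}
\pa_tv_n+\LL_n(t)v_n=-\nu^{-\frac14}\,\PP\sum_{j+k=n}(v_j\cdot\na)v_k,\label{modes}\\
\LL_n(t)v=\St v+\PP\big(inVv+\nu^{-\frac12}v_2V'\mathbf e_1\big).\notag
\end{gather}
For $n\neq0$ we write $v=(\phi',-i\alpha\phi)$, so that $\omega=\curl v=\Delta\phi$ and $\nu^{-1/2}v_2=-in\phi$. For $n=0$ the linear equation is the heat equation for the first component.

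Unless stated otherwise, constants in $\ls$ depend only on $C_*$. By \eqref{A},
\[
|U_\infty-U|+\br Y|U'|\ls\br Y^{-6},\qquad|E|\ls\min(1,\sqrt\nu Y),\qquad|E'|\ls\sqrt\nu,\qquad|E''|\ls\nu .
\]
For $\psi\in H^1_0(\R_+)$ and $n\ne0$ we shall use, often without mention,
\[
\|\psi/Y\|\le2\|\psi'\|,\qquad|\psi(Y)|^2\le\min(Y,|\alpha|^{-1})\|\na\psi\|^2,\qquad\sqrt\nu\,\|\psi\|\le|n|^{-1}\|\na\psi\| .
\]
They give the energy inequality
\begin{equation}\label{energy}
\Re(\LL_nv,v)_{L^2}\ge\|\na v\|^2-C\big(1+|n|/\br\alpha\big)\|v\|^2 .
\end{equation}

For $0<\ell\le r\le1$ put $\rho=\min(Y,r)$ and
\begin{equation}\label{norms}
\begin{gathered}
|v|_r^2=\|v\|^2+\|\rho\na v\|^2,\qquad
[f]_{r,\ell}^2=\inf_{f=g+h}\Big(\|g\|^2+r^2\|\na g\|^2+\frac{r^2}{\ell^2}\|h\|^2\Big),\\
L=1+\frac\ell r\,\min\big(\br n,\nu^{-\frac12}\big)^{\frac12}.
\end{gathered}
\end{equation}
No boundary or divergence condition is imposed on $g,h$. Both norms are Hilbert norms, and $\|f\|\ls[f]_{r,\ell}\le(r/\ell)\|f\|$. For $n\ne0$, the minimum in $L$ equals $|n|/\br\alpha$. An integration by parts gives $\|\rho\omega\|^2=\|\rho\na v\|^2+4\alpha^2\Re\int\rho\rho'\phi'\bar\phi$, and hence
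\begin{equation}\label{ell}
|v|_r\ls\|\na\phi\|+\|\rho\omega\| .
\end{equation}

\section{Resolvent estimate: the case of a frozen shear flow}\label{sec.res}

In this section the time is fixed and $U$ is concave.

\begin{prop}\label{prop.res}
There is $\lambda\ge1$, depending only on $C_*$, such that the following holds. Let $n\ne0$, $\Lambda=\Re\mu\ge\lambda|n|^{2/3}$ and $\ell=\Lambda^{-1/2}\le r\le1$. Then $\mu+\LL_n$ is invertible, and $v=(\mu+\LL_n)^{-1}\PP f$ satisfies
\[
|v|_r\ls\Lambda^{-1}L\,[f]_{r,\ell}.
\]
\end{prop}

Only the a priori estimate has to be proved. Indeed, $\mu+\LL_n$ is invertible for large $\Re\mu$, and the estimate prevents the resolvent from blowing up in the half-plane. By conjugation we may take $n>0$. With $c=i\mu/n$ and $\sigma=\Im c=\Lambda/n$, the vorticity $\omega\in H^1$ solves the Orr--Sommerfeld equation
\begin{equation}\label{OS}
A\omega=V''\phi+F,\qquad A=V-c+\frac in\Delta,\qquad F=\frac{\curl f}{in},\qquad\phi(0)=\phi'(0)=0 .
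\end{equation}

\subsection{The energy regime}

Suppose that $\sigma\br\alpha\ge C_0$, that is, $n/\br\alpha\le\Lambda/C_0$. For $C_0$ and $\lambda$ large, \eqref{energy} gives
\[
\Lambda\|v\|+\Lambda^{1/2}\|\omega\|\ls\|f\|\ls[f],\qquad [f]=[f]_{r,\ell}.
\]
In particular $n\|V''\phi\|\ls(1+n/\br\alpha)\|v\|\ls[f]$. Test \eqref{OS} with $in\rho^2\bar\omega$ and take the real part. For a nearly optimal decomposition $f=g+h$, we get
\begin{align*}
\Lambda\|\rho\omega\|^2+\|\na(\rho\omega)\|^2
&\ls\|\omega\|^2+\big([f]+r\|\na g\|+\|h\|\big)\|\rho\omega\|+r\|h\|\,\|\na(\rho\omega)\|\\
&\ls\Lambda^{-1}[f]^2+[f]\big(\|\rho\omega\|+\ell\|\na(\rho\omega)\|\big).
\end{align*}
Thus $\|\rho\omega\|\ls\Lambda^{-1}[f]$, and \eqref{ell} proves the estimate in this regime.

\subsection{Parameters in the remaining regime}

From now on $C_0$ is fixed and $\sigma\br\alpha\le C_0$. The number $\delta=\lambda^{-3/2}$ will be taken small. Set
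\[
\kappa=-U''\ge0,\qquad w=U_\infty-U\ge0,\qquad d=\min(1,|c-U_\infty|),\qquad R=\frac\ell{\sqrt\nu},\qquad B=\sigma^{-\frac32}\br\alpha^{-\frac12}.
\]
Directly from the definitions,
\begin{equation}\label{param}
\ell\le\delta\sigma,\qquad\sigma\ls d,\qquad\frac1n=\sigma\ell^2,\qquad\frac1{\alpha R}=\sigma\ell,\qquad\frac1R\ls\ell,\qquad\frac1\sigma\ls B .
\end{equation}
On $[0,2R]$ we have $|E|\ls\ell$, so that $\frac12|U-c|\le|V-c|\le2|U-c|$ there. On $[R,\infty)$ we have $Y^2\kappa+w\ls\ell^6$. Since $U'\ge0$, it follows that
\begin{equation}\label{int}
\int_0^\infty\frac{U'}{|V-c|^p}\dd Y\ls\sigma^{1-p}\quad(p=2,4),\qquad\|\sqrt\kappa\,\psi\|_{L^2(R,\infty)}\ls\ell^3\|\psi'\|\quad(\psi\in H^1_0).
\end{equation}
We also have
\begin{equation}\label{kappa}
\kappa\ls w^{\frac13}\le d^{-\frac23}(w+d).
\end{equation}
Indeed, $w\ge U_\infty/2$ on a fixed neighbourhood of $0$. Outside it, $\kappa$ is uniformly Lipschitz, so $w(Y)=\int_Y^\infty(s-Y)\kappa(s)\dd s\gtrsim\kappa(Y)^3$.

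Write $f/(in)=g+h$ and $N=\|g\|+\|\na g\|+\ell^{-1}\|h\|$. The decomposition can be chosen with $N\ls[f]_{r,\ell}/(nr)$. Since $B/(nr)\le\Lambda^{-1}L$, it remains to prove
\begin{equation}\label{goal}
\|\na\phi\|+\|\min(Y,1)\,\omega\|\ls BN .
\end{equation}
We fix a smooth cutoff $0\le\zeta_0\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{Analysis of the Airy operator}

By the Lax--Milgram theorem, $A:H^1_0\to H^{-1}$ is invertible. Its inverse $A^{-1}$ is symmetric for the bilinear pairing $\int\psi_1\psi_2$.

\begin{lem}\label{lem.airy}
Let $\theta>0$ satisfy $|\theta'|\le\theta/(4\ell)$, and let $\chi=A^{-1}(G_0+\na\cdot G_1)$. Then
\begin{equation}\label{airy1}
\|\theta\chi\|+\ell\|\theta\na\chi\|\ls\sigma^{-1}\big(\|\theta G_0\|+\ell^{-1}\|\theta G_1\|\big).
\end{equation}
Moreover, for $G\in L^2$,
\begin{equation}\label{airy2}
\|A^{-1}G\|\ls\|G/(V-c)\| .
\end{equation}
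\end{lem}

\begin{proof}
By truncation we may assume that $\theta$ is bounded. Since $1/n=\sigma\ell^2$,
\[
-\Im\int(A\chi)\,\theta^2\bar\chi\ge\sigma\Big(\|\theta\chi\|^2+\ell^2\|\theta\na\chi\|^2-\frac\ell2\|\theta\chi\|\|\theta\chi'\|\Big),
\]
and \eqref{airy1} follows. Next let $\chi=A^{-1}G$. Testing with $(V-\Re c)\bar\chi$ and taking the real part gives
\[
\|(V-\Re c)\chi\|^2\ls\|G\|\,\|(V-\Re c)\chi\|+n^{-1}\|\chi'\|\|\chi\| .
\]
By \eqref{airy1}, the last term is $\ls(\ell/\sigma)\|G\|^2$, and $\sigma\|\chi\|\ls\|G\|$. Hence $(V-c)A^{-1}$ is uniformly bounded on $L^2$. Its transpose gives \eqref{airy2}.
\end{proof}

The next lemma compares $A^{-1}$ with division by $V-c$. Let
\[
Q(\psi)=\Big\|\frac{\sqrt\kappa\,\psi}{V-c}\Big\| .
\]

\begin{lem}\label{lem.eta}
For $\psi\in H^1_0$ write $A^{-1}\psi=\eta+\chi$, where $\eta=\psi/(V-c)$. Then
\begin{gather}
\|\na\eta\|+\|\na\chi\|+\ell^{-1}\|\chi\|\ls B\|\na\psi\|,\label{eta1}\\
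\|\sqrt\kappa\,(V-c)\chi\|\ls\ell\big(\|\na\psi\|+Q(\psi)\big).\label{eta2}
\end{gather}
\end{lem}

\begin{proof}
We have $A\chi=-\frac in\Delta\eta$. For every weight as in Lemma \ref{lem.airy}, therefore,
\begin{equation}\label{chi}
\|\theta\chi\|+\ell\|\theta\na\chi\|\ls\ell\|\theta\na\eta\| .
\end{equation}
Note that $\|E'\psi\|\ls\sigma\|\na\psi\|$ and $U'|\psi|^2\ls\br\alpha^{-1}\|\na\psi\|^2$. With \eqref{int} this gives
\[
\|\na\eta\|\ls\sigma^{-1}\|\na\psi\|+\|U'\psi/(V-c)^2\|\ls B\|\na\psi\|,
\]
and \eqref{eta1} follows by taking $\theta=1$.

For \eqref{eta2}, define $m>0$ by $m(Y)^2=\ell+\sup_{s>0}\kappa(s)e^{-|Y-s|/(8\ell)}$. Then $|m'|\le m/(16\ell)$ and $\kappa\le m^2\ls1$. Using the bound on $U'''$ when $|s-Y|\le Y/2$, and the exponential factor otherwise, we find
\[
m^2\ls\kappa+\ell/\min(Y,1).
\]
For small $\delta$ the weight $\theta=m|V-c|$ is admissible, and
\[
\|\theta\na\eta\|^2\ls\|\na\psi\|^2+Q(\psi)^2+\ell\int_0^\infty\frac{U'^2|\psi|^2}{\min(Y,1)|V-c|^2}\dd Y .
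\]
Since $U'|\psi|^2/\min(Y,1)\le\br YU'\|\psi'\|^2$, the last term is $\ls(\ell/\sigma)\|\psi'\|^2$ by \eqref{int}. We conclude by \eqref{chi}.
\end{proof}

\begin{lem}\label{lem.source}
We have $\|A^{-1}F\|\ls BN$, and $|\int FA^{-1}\psi|\ls BN\|\na\psi\|$ for all $\psi\in H^1_0$. If $\psi$ is supported in $[0,2R]$, then
\begin{equation}\label{source}
\Big|\int FA^{-1}\psi\Big|\ls\sigma d^{-\frac23}BN\|\na\psi\| .
\end{equation}
\end{lem}

\begin{proof}
Since $F=\curl(g+h)$, the first two claims follow from \eqref{airy1} and \eqref{eta1}. By \eqref{eta1} again,
\[
\Big|\int(\curl h)(\eta+\chi)\Big|+\Big|\int(\curl g)\chi\Big|\ls\ell BN\|\na\psi\| .
\]
It remains to bound $\int(\curl g)\eta$. Let $R_d=Cd^{-1/6}$, with $C\ge1$ so large that $w(R_d)\le d/4$, and let $\zeta_d=\zeta_0(Y/R_d)$. Where $w\le d/2$ we have $|U-c|\ge d/2$. Where $w\ge d/2$, concavity gives $R_dU'(Y)\ge U(R_d)-U(Y)\ge d/4$. Hence
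\[
\int_0^{2R_d}\frac{\dd Y}{|U-c|^2}\ls\frac{R_d}{d^2}+\frac{R_d}{d\sigma}\ls\frac{R_d}{d\sigma},
\qquad
\|\zeta_d\eta\|^2\ls\frac{R_d^2}{\br\alpha d\sigma}\|\na\psi\|^2\ls\big(\sigma d^{-\frac23}B\big)^2\|\na\psi\|^2 .
\]
This bounds $\int(\curl g)\zeta_d\eta$ as required. For $R_d\le Y\le2R$ we have $|V-c|\ge d/4$ and $YU'\ls d$. By Hardy's inequality, $\|\na((1-\zeta_d)\eta)\|\ls d^{-1}\|\na\psi\|$. Since $\|g\|\le N/\br\alpha$, an integration by parts gives
\[
\Big|\int(\curl g)(1-\zeta_d)\eta\Big|\ls\frac N{\br\alpha d}\|\na\psi\| .
\]
This is acceptable because $\sigma^{1/2}\ls d^{1/3}$.
\end{proof}

\subsection{The boundary corrector}

Decompose
\[
\omega=\omega_s+\omega_b,\qquad\omega_s=A^{-1}(V''\phi+F),\qquad A\omega_b=0 .
\]
Let $\phi_s,\phi_b\in H^2\cap H^1_0$ solve $\Delta\phi_s=\omega_s$ and $\Delta\phi_b=\omega_b$. Then $\phi=\phi_s+\phi_b$, and the no-slip condition reads $\phi_b'(0)=-\phi_s'(0)$.

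\begin{lem}\label{lem.bl}
We have $\|Y\omega_b\|+\|\na\phi_b\|+\ell^{-1}\|\phi_b\|_{L^\infty}\ls|\phi_s'(0)|\ls\|\na\phi_s\|+\|\omega_s\|$.
\end{lem}

\begin{proof}
Let $k=(\alpha^2+\mu)^{1/2}$. Then $\Re k\ge\max(\alpha,\ell^{-1},|k|/\sqrt2)$ and $Ae^{-kY}=Ve^{-kY}$. Hence
\[
\omega_b=\omega_b(0)\big(e^{-kY}+W\big),\qquad W=-A^{-1}(Ve^{-kY}).
\]
As $|V|\ls Y$, \eqref{airy1} gives $\|e^{Y/(4\ell)}W\|\ls\sigma^{-1}|k|^{-3/2}$, and so
\[
\|W\|_{L^1}+\ell^{-1}\|YW\|_{L^1}+\|YW\|\ls\delta/|k| .
\]
Now $-\phi_b'(0)=\int e^{-\alpha Y}\omega_b=\omega_b(0)\big((k+\alpha)^{-1}+O(\delta/|k|)\big)$. For small $\delta$ we obtain $|\omega_b(0)|\ls|k|\,|\phi_s'(0)|$, and then
\[
\|Y\omega_b\|+\ell^{-1}\|Y\omega_b\|_{L^1}\ls|\phi_s'(0)| .
\]
Hardy's inequality gives $\|\na\phi_b\|\le2\|Y\omega_b\|$. The Dirichlet Green function of $-\Delta$ at $(Y,s)$ lies between $0$ and $s$, so $\|\phi_b\|_{L^\infty}\le\|Y\omega_b\|_{L^1}$. The last inequality of the lemma is the trace theorem.
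\end{proof}

\subsection{Rayleigh's identity and proof of Proposition \ref{prop.res}}

Let $\zeta=\zeta_0(Y/R)$, $\Phi=\zeta\phi_s$, and
\[
\cN^2=\|\na\Phi\|^2+\int_0^\infty\frac{\kappa(w+d)|\Phi|^2}{|V-c|^2}\dd Y,\qquad Z=\|\na\phi_s\|+\|\omega_s\|+d^{-\frac13}\cN .
\]
By Lemma \ref{lem.bl}, \eqref{goal} will follow from $Z\ls BN$. Note that $Q(\Phi)\le d^{-1/2}\cN$, and that $Q(\phi_s)\ls d^{-1/6}Z$ by \eqref{int}.

\medskip\noindent\emph{Step 1: an approximate Rayleigh equation.}
Pairing the definition of $\omega_s$ with $\psi\in H^1_0$, and using the notation of Lemma \ref{lem.eta}, we get
\begin{gather}
\int(\phi_s'\psi'+\alpha^2\phi_s\psi)-\int\frac{\kappa\phi_s\psi}{V-c}=-\int FA^{-1}\psi+\mathcal E(\psi),\label{weak}\\
\mathcal E(\psi)=\int\kappa\phi_s\chi+\int\kappa\phi_b(\eta+\chi)-\int E''\phi\,A^{-1}\psi .\notag
\end{gather}
The first integral in $\mathcal E$ is at most $Q(\phi_s)\|\sqrt\kappa(V-c)\chi\|$. For the second, $\|\sqrt\kappa\phi_b\|\ls\ell Z$ by Lemma \ref{lem.bl}, and $\|\sqrt\kappa(\eta+\chi)\|\ls\|\na\psi\|+Q(\psi)$ by \eqref{eta2}. The third is $\ls n^{-2}\sigma^{-1}Z\|\na\psi\|$. Altogether,
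\begin{equation}\label{err}
|\mathcal E(\psi)|\ls\ell d^{-\frac16}Z\big(\|\na\psi\|+Q(\psi)\big).
\end{equation}

\noindent\emph{Step 2: coercivity.}
Let $I=\|\na\Phi\|^2-\int\kappa|\Phi|^2/(V-c)$. We claim that
\begin{equation}\label{coer}
\cN^2\ls\frac d\sigma\,|I| .
\end{equation}
If $|c|$ exceeds a large constant, Hardy's inequality gives $\cN^2\ls\|\na\Phi\|^2\le2|I|$, which suffices. Otherwise we use
\[
\Im I=-\sigma Q(\Phi)^2,\qquad\Re I=\|\na\Phi\|^2+\int\frac{\kappa w|\Phi|^2}{|V-c|^2}-\int\frac{\kappa\,(U_\infty-\Re c+E)|\Phi|^2}{|V-c|^2}.
\]
On the support of $\Phi$ we have $|U_\infty-\Re c+E|\ls d$, and \eqref{coer} follows.

Take $\psi=\zeta\bar\Phi$ in \eqref{weak}. By \eqref{param}, the left side is $I+O(\sigma\ell Z^2)$, and $\|\na\psi\|\ls\cN$. Also $Q(\psi)\le d^{-1/2}\cN$. From \eqref{source}, \eqref{err} and \eqref{coer} we get $\cN^2\ls d\ell Z^2+d^{1/3}(BN+\delta Z)\cN$. Therefore
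\begin{equation}\label{Z1}
d^{-\frac13}\cN\ls BN+\delta^{\frac12}Z .
\end{equation}

\noindent\emph{Step 3: velocity and vorticity.}
At each point of $[0,R]$, either $|V-c|\ge1$ or $|V-c|\ls w+d$. With Hardy's inequality and \eqref{int}, this gives $\int\kappa|\phi_s|^2/|V-c|\ls\cN^2+\delta Z^2$. Take $\psi=\bar\phi_s$ in \eqref{weak}. Since $\ell d^{-1/3}\ls\delta$, Lemma \ref{lem.source} and \eqref{err} yield
\begin{equation}\label{Z2}
\|\na\phi_s\|^2\ls\cN^2+BNZ+\delta Z^2 .
\end{equation}
Finally, by \eqref{airy2}, \eqref{kappa}, \eqref{int} and Lemmas \ref{lem.source} and \ref{lem.bl},
\begin{equation}\label{Z3}
\|\omega_s\|\ls BN+\Big\|\frac{\kappa\phi_s}{V-c}\Big\|+\frac{\|\kappa\phi_b\|+\nu\|\phi\|}\sigma\ls BN+d^{-\frac13}\cN+\delta Z .
\end{equation}
For $\delta$ small, \eqref{Z1}--\eqref{Z3} give $Z\ls BN$. This proves Proposition \ref{prop.res}.\qed

\section{Linear evolution: the case of a time-dependent shear flow}\label{sec.time}

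Assume that $U(t,\cdot)$ is concave for all $t$. For $n\in\mathbb Z$ we study
\begin{equation}\label{lin}
\pa_tv+\LL_n(t)v=\PP f\quad\text{on }(0,T'),\qquad v(0)=v^0\in\mathcal H_\alpha,
\end{equation}
where $T'\le\min(T,1)$. The parameters in \eqref{norms} now depend on $n$ and $t$:
\[
\Lambda=\br n^{\frac23}t^{-\frac34},\qquad\ell=\Lambda^{-\frac12},\qquad r=\max(\sqrt t,\ell),\qquad\Theta=8\br n^{\frac23}t^{\frac14}=2\int_0^t\Lambda .
\]
We write $[f]$ for $[f]_{r,\ell}$. Since $\ell/r\le(t\Lambda)^{-1/2}$,
\begin{equation}\label{Lbound}
L\ls\br n^{\frac16}t^{-\frac18},\qquad L\le1+\nu^{-\frac14}(t\Lambda)^{-\frac12}.
\end{equation}

\subsection{Space-time estimate}

\begin{prop}\label{prop.lin}
If $T'$ is small enough, depending only on $C_*$, then
\[
\big\|e^{-\Theta}\Lambda^{\frac12}|v|_r\big\|_{L^2(0,T')}+\br n^{-\frac12}\sup_{t\le T'}e^{-\Theta}\|v\|\ls D:=\br n^{\frac12}\|v^0\|+\big\|e^{-\Theta}\Lambda^{-\frac12}L[f]\big\|_{L^2(0,T')}.
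\]
\end{prop}

\begin{proof}
By \eqref{energy},
\begin{equation}\label{en2}
\frac12\frac{\mathrm d}{\mathrm dt}\|v\|^2+\|\na v\|^2\le C\br n\|v\|^2+\|f\|\|v\| .
\end{equation}
After multiplication by $e^{-2\Theta}$, this shows that the bound on the supremum follows from the bound on the first term.

Let $t_j=j^4\br n^{-8/3}$, so that $\Theta(t_j)=8j$ and $t_j\Lambda(t_j)=j$, and let $I_j=[t_j,t_{j+1}]$. All intervals are understood to be intersected with $[0,T']$. On $(0,t_2]$ the quantities $\br nt$ and $\Theta$ are bounded, and $r\approx\ell$. So \eqref{en2} gives
\begin{equation}\label{short}
\big\|\Lambda^{\frac12}|v|_r\big\|_{L^2(0,t_2)}\ls\sup_{t\le t_2}\|v\|+\|\na v\|_{L^2(0,t_2;L^2)}\ls\|v^0\|+\big\|\Lambda^{-\frac12}[f]\big\|_{L^2(0,t_2)} .
\end{equation}
This finishes the proof if $t_2\ge T'$, in particular if $n=0$.

Otherwise, let $\xi(t)$ vanish for $t\le t_1$, equal $1$ for $t\ge t_2$, and be affine in between. Then $\tilde v=\xi v$ has zero datum and force $\tilde f=\xi f+\dot\xi v$, where $|\dot\xi|\ls\Lambda\mathbf 1_{I_1}$. On $(0,t_2]$, $L$ is comparable to a number that is independent of $t$ and at most $2\br n^{1/2}$. Set, for $j\ge1$,
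\[
x_j=\big\|e^{-\Theta}\Lambda^{\frac12}|\tilde v|_r\big\|_{L^2(I_j)},\qquad y_j=\big\|e^{-\Theta}\Lambda^{-\frac12}L[\tilde f]\big\|_{L^2(I_j)} .
\]
By \eqref{short}, $\sum y_j^2\ls D^2$. We have to show that $\sum x_j^2\ls D^2$.

Fix $j\ge1$ with $t_j<T'$, and mark values at $t_j$ by the index $j$. Thus $r_j=\sqrt{t_j}$. Write $\tilde V=V(t_j)-V(t)$, and define $\tilde U,\tilde E$ likewise. Then
\[
\pa_t\tilde v+\LL_n(t_j)\tilde v=\PP(\tilde f+g+h),\qquad g=in\big(\tilde V\tilde v-\tilde\phi\,\tilde U'\mathbf e_1\big),\qquad h=-in\tilde\phi\,\tilde E'\mathbf e_1,
\]
where $\tilde\phi$ is the stream function of $\tilde v$. We have $|\int_t^{t_j}s^{-1/2}\dd s|\le2|t-t_j|/r_j$ and $\tilde V|_{Y=0}=0$. Hence \eqref{A} gives
\[
\frac{r_j|\tilde V|}{\min(Y,r_j)}+|Y\tilde U'|+r_j\big(|\tilde V'|+|\tilde U'|+|Y\tilde U''|\big)\ls|t-t_j| .
\]
By Hardy's inequality, $\|g\|+r_j\|\na g\|\ls|n||t-t_j|\,|\tilde v|_{r_j}$. Also $\|h\|\ls\|\tilde v\|$. Consequently
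\begin{equation}\label{freeze}
[g+h]_{r_j,\ell_j}\ls\big(|n||t-t_j|+\Lambda_j^{\frac12}\big)|\tilde v|_{r_j}.
\end{equation}

For small $T'$ we have $\Lambda_j\ge\lambda|n|^{2/3}$. By Proposition \ref{prop.res}, the analytic semigroup generated by $-\LL_n(t_j)$ has growth bound less than $\Lambda_j$. Extend the force by zero after $I_j$ and take the Laplace transform on the line $\Re\mu=\Lambda_j$. Plancherel's theorem and Proposition \ref{prop.res} give
\[
\big\|e^{\Lambda_j(t_j-t)}|\tilde v|_{r_j}\big\|_{L^2(I_j)}\ls\Lambda_j^{-1}L_j\big\|e^{\Lambda_j(t_j-t)}[\tilde f+g+h]_{r_j,\ell_j}\big\|_{L^2(t_1,t_{j+1})}.
\]
For $t\in I_l$ with $1\le l\le j$, we have $-15\le\Lambda_j(t_j-t)\le4(j-l)$, the upper bound because $\Lambda$ decreases. Since $j/l\le1+j-l$, the values of $\Lambda,\ell,r,L$ at $t$ and at $t_j$, and the corresponding norms, agree up to a factor $C(1+j-l)^C$. By \eqref{Lbound},
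\[
\Lambda_j^{-1}L_j\big(|n|\Lambda_j^{-1}+\Lambda_j^{\frac12}\big)\ls t_j^{\frac14}.
\]
Multiplying by $e^{-8j}\Lambda_j^{1/2}$ and using \eqref{freeze}, we arrive at
\[
x_j\ls\sum_{l=1}^je^{-4(j-l)}(1+j-l)^C\big(y_l+T'^{\frac14}x_l\big).
\]
There are finitely many $x_j$, all finite. Young's inequality for sequences concludes the proof when $T'$ is small.
\end{proof}

\subsection{Smoothing in the normal variable}

At time $t$ and on the mode $n$, define
\[
\tn v=\|v\|+\frac{\sqrt t}{\br n}\|\na v\|+\frac t{\br n^2}\|\na^2v\|,\qquad\|f\|_{(1)}=\|f\|+\sqrt t\,\|\na f\| .
\]

\begin{prop}\label{prop.smooth}
If $T'$ is small enough, depending only on $C_*$, the solution of \eqref{lin} satisfies
\[
\sup_{t\le T'}e^{-\Theta}\tn v\ls\sup_{t\le T'}e^{-\Theta}\big(\|v\|+t\br n^{-2}\|f\|_{(1)}\big).
\]
\end{prop}

\begin{proof}
We use the classical bounds $\|\na^2v\|\ls\|\St v\|$ and $\|\na\PP G\|\ls\|\na G\|$, which are uniform in $\alpha$ by scaling. We first show that, for $0<\tau\le t$,
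\begin{equation}\label{stokes}
\|\St e^{-\tau\St}\PP G\|\ls\tau^{-\frac34}t^{-\frac14}\|G\|_{(1)}.
\end{equation}
If $\alpha^2\tau\ge1$, the left side is at most $\tau^{-1}\|G\|\le\tau^{-1/2}\|\na G\|$, which suffices. Otherwise let $\beta=(\PP G)_1(0)$, so that $|\beta|\ls t^{-1/4}\|G\|_{(1)}$. Let $G_b=(\psi',-i\alpha\psi)$ with $\psi=\beta Ye^{-Y/\sqrt\tau}$. Then $\|G_b\|+\sqrt\tau\|\na G_b\|\ls\tau^{1/4}|\beta|$, and $\PP G-G_b$ lies in $\mathcal H_\alpha\cap H^1_0=D(\St^{1/2})$. The left side of \eqref{stokes} is therefore at most $\tau^{-1}\|G_b\|+\tau^{-1/2}\|\na(\PP G-G_b)\|$, and \eqref{stokes} follows.

Now $\pa_tv+\St v=\PP G$ with $G=f-inVv-\nu^{-1/2}v_2V'\mathbf e_1$. By Hardy's inequality, $\|G-f\|\ls\br n\|v\|$ and $\|G-f\|_{(1)}\ls\br n\|v\|_{(1)}$. Assume that the right side in the proposition is finite. Duhamel's formula on $[t/2,t]$ shows first that $\sqrt t\|\na v\|$ is bounded. Combined with \eqref{stokes}, it then gives
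\[
\frac t{\br n^2}\|\na^2v(t)\|\ls\sup_{[t/2,t]}\Big(\|v\|+\frac t{\br n}\|v\|_{(1)}+\frac t{\br n^2}\|f\|_{(1)}\Big).
\]
Since $\|\na v\|^2\le\|v\|\|\Delta v\|$, the same bound holds for $\tn{v(t)}$. The middle term is at most $t\tn v$. As $e^{-\Theta}$ decreases, this term can be absorbed for small $T'$.
\end{proof}

\section{Nonlinear stability}\label{sec.nl}

\begin{lem}\label{lem.bil}
Let $n=j+k$ with $|j|\le|k|$. Let $p$ and $q$ belong to the domain of $\St$ on the modes $j$ and $k$ respectively, and consider on the mode $n$
\[
\Gamma=\nu^{-\frac14}\big((p\cdot\na)q+(q\cdot\na)p\big).
\]
For $0<t\le1$, with each norm taken on the mode of its argument and with $L,\Lambda$ taken on the mode $n$,
\[
L[\Gamma]\ls\br j^Ct^{\frac18}\Lambda\,\tn p\,|q|_r,\qquad t\br n^{-2}\|\Gamma\|_{(1)}\ls\br j^Ct^{\frac12}\tn p\,\tn q .
\]
\end{lem}

\begin{proof}
In this proof, $\ls$ may hide a fixed power of $\br j$. Since $|n|\le2|k|$ and $\br k\le2\br j\br n$, we may compute $L$, $\Lambda$ and the norms of $\Gamma$ on the mode $k$. We may assume that $k\neq0$, as otherwise $\Gamma=0$, and then that $k>0$. Put $\alpha=k\sqrt\nu$ and normalize $\tn p=1$. Then $\|p'\|\ls t^{-1/2}$ and $\|p''\|\ls t^{-1}$. Using $p(0)=0$, $p_2'=-ij\sqrt\nu p_1$ and $\sqrt t\le r\le t^{1/4}$, we obtain
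\[
|p|\ls\min\big(t^{-\frac14},\,t^{-\frac12}\rho^{\frac12},\,t^{-\frac34}\rho\big),\qquad|p'|\ls t^{-\frac34},\qquad\nu^{-\frac14}|p_2|\ls\min(1,Yt^{-\frac14})\le\frac\rho r .
\]
For $q$ we have $\|q_2\|_{L^\infty}\le\alpha^{1/2}\|q\|$ and $\|\na q_2\|=\alpha\|q\|$. Split $\Gamma=\Gamma_1+\Gamma_2+\Gamma_3$, with
\[
\Gamma_1=i\nu^{\frac14}(kp_1q+jq_1p),\qquad\Gamma_2=\nu^{-\frac14}q_2p',\qquad\Gamma_3=\nu^{-\frac14}p_2q' .
\]

For the first estimate, normalize $|q|_r=1$. Then $\|\Gamma_3\|\ls1/r$, so $[\Gamma_3]\ls\Lambda^{1/2}\le k^{1/2}t^{-1/2}$. Since $\|\rho^{1/2}q\|^2\le\|q\|\|\rho q\|\le1/\alpha$,
\[
\|\Gamma_1\|+\|\Gamma_2\|\ls k^{\frac12}t^{-\frac12}.
\]
If $r=\ell$, this also bounds $[\Gamma_1+\Gamma_2]$. If $r=\sqrt t$, we have two options. Differentiating gives
\[
r\|\na\Gamma_1\|+r\|\na\Gamma_2\|\ls k^{\frac12}t^{-\frac12}+\nu^{\frac14}kt^{-\frac14}.
\]
Alternatively, we stay in $L^2$. We have $\|\Gamma_1\|\ls\nu^{1/4}kt^{-3/4}\|\rho q\|\ls\nu^{-1/4}t^{-3/4}$ and $\|\Gamma_2\|\ls\nu^{-1/4}t^{-3/4}$, so $[\Gamma_1+\Gamma_2]\ls\nu^{-1/4}\Lambda^{1/2}t^{-1/4}$. In all cases,
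\[
[\Gamma]\ls k^{\frac12}t^{-\frac12}+t^{-\frac14}X,\qquad X=\min\big(\nu^{\frac14}k,\ \nu^{-\frac14}\Lambda^{\frac12}\big).
\]
The first bound in \eqref{Lbound} gives $Lk^{1/2}t^{-1/2}\ls t^{1/8}\Lambda$. The second, together with $X\le k^{1/2}\Lambda^{1/4}$, gives
\[
LX\le k^{\frac12}\Lambda^{\frac14}+k(t\Lambda)^{-\frac12}=\big(t^{\frac9{16}}+t^{\frac58}\big)\Lambda .
\]
This proves the first estimate.

For the second, the bounds on $p$ and $q_2$ above, and $\nu^{-1/4}|p_2'|\ls t^{-1/4}$, give
\[
\|\Gamma_1+\Gamma_2\|_{(1)}\ls kt^{-\frac12}\|q\|_{(1)},\qquad\|\Gamma_3\|_{(1)}\ls\|\na q\|+\sqrt t\,\|\na^2q\| .
\]
Both right sides are $\ls k^2t^{-1/2}\tn q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Constants may now depend on $K,K'$. Let $K_0=(K-K')/2$, assume $8T'^{1/4}\le K_0/2$, and set
\[
\cW_n(t)=\exp\Big(K'|n|^\gamma+\big(K_0-8t^{\frac14}\big)\br n^{\frac23}\Big).
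\]
This is $e^{-\Theta}$ times a factor independent of $t$. Since $\gamma\ge\frac23$, we have $\br n^{1/2}\cW_n(0)\ls e^{K|n|^\gamma}$. For $|j|\le|k|$, concavity of the power gives $\br{j+k}^{2/3}\le\br k^{2/3}+\frac23\br j^{2/3}$, and hence
\begin{equation}\label{weights}
\cW_{j+k}\le\cW_j\cW_k\,e^{-K_0\br j^{2/3}/6}.
\end{equation}
For sequences $v=(v_n)$ and $f=(f_n)$, with $v_n(t)\in D(\St)$ for $t>0$, define
\begin{align*}
\|v\|_{\mathcal Z}&=\sup_n\Big(\big\|\cW_n\Lambda^{\frac12}|v_n|_r\big\|_{L^2(0,T')}+\br n^{-\frac12}\sup_{t\le T'}\cW_n\tn{v_n}\Big),\\
\|f\|_{\mathcal F}&=\sup_n\Big(\big\|\cW_n\Lambda^{-\frac12}L[f_n]\big\|_{L^2(0,T')}+\br n^{-\frac52}\sup_{t\le T'}t\,\cW_n\|f_n\|_{(1)}\Big).
\end{align*}
By Propositions \ref{prop.lin} and \ref{prop.smooth}, the solution of the linear problems \eqref{lin} with the datum corresponding to $a$ satisfies
\[
\|v\|_{\mathcal Z}\ls\nu^{-\frac12}\|a\|_{\gamma,K}+\|f\|_{\mathcal F}.
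\]
The right side of \eqref{modes} is $-\PP\mathcal B(v,v)_n$, where
\[
\mathcal B(v,\tilde v)_n=\frac12\nu^{-\frac14}\sum_{j+k=n}\big((v_j\cdot\na)\tilde v_k+(\tilde v_k\cdot\na)v_j\big).
\]
Apply Lemma \ref{lem.bil} to each term, with $p$ the factor of lower frequency, which we estimate uniformly in time. The exponential in \eqref{weights} absorbs all powers of the lower frequency and makes the sum converge. Thus
\[
\|\mathcal B(v,\tilde v)\|_{\mathcal F}\ls T'^{\frac18}\|v\|_{\mathcal Z}\|\tilde v\|_{\mathcal Z}.
\]
If $MT'^{1/8}$ is small enough, the contraction principle gives a solution of \eqref{modes} with $\|v\|_{\mathcal Z}\ls\nu^{-1/2}\|a\|_{\gamma,K}$. By \eqref{en2} it lies in the energy class, so it is the solution of \eqref{pert}. Finally,
\[
\|v_n\|+t^{\frac14}\|v_n\|_{L^\infty}+t^{\frac12}\|\na v_n\|\ls\br n\tn{v_n}\ls e^{-K'|n|^\gamma}\nu^{-\frac12}\|a\|_{\gamma,K}.
\]
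Returning to $u$ and summing over $n$ gives \eqref{main}.
\end{proof}

\section{Optimality of the assumptions}\label{sec.opt}

\subsection{Size of the perturbation}

The idea is that a vertical velocity of size $m\sqrt\nu$ bends a shear oscillation of wavelength $\sqrt\nu$, and so creates frequencies of order $m$ in $x$. In this subsection we use the original variables, and $\na^\perp=(\pa_y,-\pa_x)$.

\begin{proof}[Proof of Theorem \ref{thm.size}]
Fix a real, nonzero $\theta\in C_c^\infty(0,\infty)$. For $m\ge1$ let
\[
a=\sqrt\nu\,\big(m\,b^0+\theta(y)\cos(y/\sqrt\nu)\,\mathbf e_1\big),\qquad b^0=\na^\perp\big(\theta(y)\cos x\big).
\]
Then $\|a\|_{\gamma,K}\le C_1m\sqrt\nu$, with $C_1$ independent of $m$ and $\nu$. Suppose that the inequality of the theorem fails for these data along a sequence $\nu\to0$. Then $z=u/\sqrt\nu$ satisfies
\begin{equation}\label{contra}
\|z(t)\|_{L^2}+\|\pa_x^2z(t)\|_{L^2}\le CC_1m,\qquad0<t\le T' .
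\end{equation}
We show that this is impossible for large $m$. The theorem then holds with $M=C_1m$.

For every divergence-free $\Psi\in C_c^\infty(\Omega)^2$,
\begin{equation}\label{test}
\frac{\mathrm d}{\mathrm dt}\int z\cdot\Psi=\int\Big(V^\nu z\cdot\pa_x\Psi-z_2\,\pa_yV^\nu\,\Psi_1+\sqrt\nu\,z\cdot(z\cdot\na)\Psi+\nu z\cdot\Delta\Psi\Big).
\end{equation}
On compact subsets of $\{y>0\}$, $V^\nu\to U^E$ in $C^1$, uniformly in time. Along a subsequence, therefore, $z(t)$ converges weakly in $L^2_\sigma$ for every $t$. The limit is $mb(t)$, where
\[
\pa_tb+\PP\big(U^E\pa_xb+b_2\pa_yU^E\mathbf e_1\big)=0,\qquad b(0)=b^0 .
\]
On each Fourier mode this is a linear differential equation with a bounded operator. Hence $b$ is unique, is independent of $m$, and has only the modes $\pm1$. Since $b$ is divergence free, $b_2$ is bounded and continuous. Likewise $\pa_yz_2=-\pa_xz_1$, so $z_2(t)$ is bounded in $H^1$ by \eqref{contra}. Thus $z_2\to mb_2$ strongly in $L^2(0,T';L^2_{\rm loc})$.

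Let $\Xi$ be a weak-$*$ limit of $z_1e^{-iy/\sqrt\nu}$ in $L^\infty(0,T';L^2)$. For $\psi\in C_c^\infty(\Omega)$, take $\Psi=\na^\perp(i\sqrt\nu\,\psi e^{-iy/\sqrt\nu})$ in \eqref{test}. Up to errors that are uniformly $O(\sqrt\nu)$,
\[
\Psi=\psi e^{-iy/\sqrt\nu}\mathbf e_1,\qquad\pa_x\Psi=\pa_x\psi\,e^{-iy/\sqrt\nu}\mathbf e_1,\qquad\sqrt\nu\,\pa_y\Psi=-i\Psi,\qquad\nu\Delta\Psi=-\Psi .
\]
The strong convergence of $z_2$ lets us pass to the limit in the quadratic term. With the Riemann--Lebesgue lemma, it also shows that the term containing $\pa_yV^\nu$ tends to zero. We obtain
\[
\pa_t\Xi+U^E\pa_x\Xi+(1+imb_2)\,\Xi=0,\qquad\Xi|_{t=0}=\theta/2 .
\]
Hence $\Xi=\frac12\theta e^{-t}e^{-imS}$, where $S$ is the real solution of $(\pa_t+U^E\pa_x)S=b_2$ with $S|_{t=0}=0$. It follows that
\[
|\pa_x^2\Xi|\ge\tfrac12m^2e^{-t}|\theta|\,(\pa_xS)^2 .
\]
The function $S$ does not depend on $m$, and $\pa_xS/t\to\theta\cos x$ as $t\to0$. So $\|\pa_x^2\Xi\|_{L^\infty(0,T';L^2)}\ge c_1m^2$, with $c_1>0$ independent of $m$. This contradicts \eqref{contra} when $m>CC_1/c_1$.
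\end{proof}

\subsection{Concavity of the profile}

The following form of Tollmien's criterion is proved in the appendix.

\begin{prop}\label{prop.tol}
Let $U=U(Y)$ satisfy the first two lines of \eqref{A}. If $U$ is not concave, there are $\alpha>0$, $c$ with $\Im c>0$, and a nonzero $\phi\in H^2\cap H^1_0(\R_+)$ such that
\begin{equation}\label{ray}
(U-c)(\phi''-\alpha^2\phi)=U''\phi .
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm.shape}]
Let $\alpha$ be given by Proposition \ref{prop.tol} for $U_0=U(0,\cdot)$, and take $\nu=(\alpha/n)^2$ with $n\to\infty$. On $\mathcal H_\alpha$, the operator $\mathcal Gv=-i\alpha\PP(U_0v)$ is bounded and skew-adjoint. The operator $\mathcal Kv=-\PP(v_2U_0'\mathbf e_1)$ is compact, because $v_2\in H^1$ and $U_0'$ decays. So the spectrum of $\mathcal G+\mathcal K$ in the open right half-plane consists of isolated eigenvalues of finite multiplicity. It contains $-i\alpha c$.

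Let $\Pi$ be the spectral projection on the eigenvalues of largest real part. There are $0<b_1<b_2$ such that $S_0=e^{\tau(\mathcal G+\mathcal K)}$ satisfies, for $\tau\ge0$,
\[
\|S_0(1-\Pi)v\|\le C_2e^{b_1\tau}\|v\|,\qquad\|S_0\Pi v\|\ge C_2^{-1}e^{b_2\tau}\|\Pi v\| .
\]
We can therefore fix $\tau$ so large that every operator $S$ with $\|S-S_0\|\le3$ preserves the cone $\{\|(1-\Pi)v\|\le\|\Pi v\|\}$ and satisfies $\|\Pi Sv\|\ge2\|\Pi v\|$ on it.

We claim that the evolution operator $S$ of $\pa_t+\LL_n(t)$ from time $s$ to time $s+\tau\sqrt\nu$ satisfies $\|S-S_0\|\le3$ when $s$ and $\nu$ are small. Let $s,\nu\to0$ along any sequence, and use the time variable $(t-s)/\sqrt\nu$. The generator is then
\[
\big(-\sqrt\nu\,\St-i\alpha\PP V\big)+\mathcal K_\nu,\qquad\mathcal K_\nu v=-\PP(v_2V'\mathbf e_1).
\]
By \eqref{A}, $\mathcal K_\nu\to\mathcal K$ in norm, and $V\to U_0$ boundedly and locally uniformly. The operator in parentheses generates contractions. By the weak formulation, they converge weakly to the unitary group of $\mathcal G$. Contractions that converge weakly to a unitary operator converge strongly, and so do their adjoints. Since $\mathcal K$ is compact, every term of order at least one in the Dyson series of $S$ in powers of $\mathcal K_\nu$ converges in norm to the corresponding term for $S_0$. The series converges uniformly, and the terms of order zero differ by at most $2$ in norm. This proves the claim.

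Fix a small $t_0\in(0,T']$. Starting from a nonzero vector in the range of $\Pi$ and iterating $\lfloor t_0/(\tau\sqrt\nu)\rfloor$ times, we find that the linearized flow amplifies the mode $n$ by at least $e^{c_2n}$ before time $t_0$. Here $c_2>0$ is fixed and $n$ is large. Let $a^0$ be the corresponding real datum, with modes $\pm n$. Then $\|a^0\|_{\gamma,K}\le e^{Kn^\gamma}\|a^0\|_{L^2}$, and $e^{c_2n}>2Ce^{Kn^\gamma}$ for large $n$ because $\gamma<1$. For fixed $\nu$, the usual two-dimensional energy estimate shows that the solution with datum $\varepsilon a^0$, divided by $\varepsilon$, converges to the linearized solution in $C([0,T'];L^2)$ as $\varepsilon\to0$. The theorem follows.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop.tol}}

We assume that \eqref{ray} has no nonzero solution in $H^2\cap H^1_0$ for any $\alpha>0$ and $\sigma=\Im c>0$, and we prove that $U$ is concave. Constants may depend on $U$. In terms of $\eta=\phi/(U-c)$, the equation reads
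\begin{equation}\label{eta}
\big((U-c)^2\eta'\big)'=\alpha^2(U-c)^2\eta .
\end{equation}

\noindent\emph{Step 1: $U$ has no critical value other than $U_\infty$.}
Suppose that $U'(Y_0)=0$ for some $Y_0\ge0$, with $c_0=U(Y_0)\ne U_\infty$. Let $\varepsilon=|U_\infty-c_0|/4$, and choose $Y_1>Y_0$ with $|U-U_\infty|\le\varepsilon$ on $[Y_1,\infty)$. For $\Im c>0$ define
\[
m(c)=\int_0^{Y_1}\frac{\dd Y}{U-c},\qquad h(c)=\Im m(c)=\sigma\int_0^{Y_1}\frac{\dd Y}{|U-c|^2}.
\]

We first derive a long-wave dispersion relation for $|c-c_0|\le\varepsilon$. Put $\varrho=(U-c)^2/(U_\infty-c)^2$ and $\mathbf y=e^{\alpha Y}(\eta,-\varrho\eta'/\alpha)$. A decaying solution of \eqref{eta} is given by the Volterra equation
\begin{gather*}
\mathbf y(Y)=\begin{pmatrix}1\\1\end{pmatrix}+\alpha\int_Y^\infty e^{-\alpha(s-Y)\mathsf M}\,\mathsf N(s)\,\mathbf y(s)\dd s,\\
\mathsf M=\begin{pmatrix}1&-1\\-1&1\end{pmatrix},\qquad\mathsf N=\begin{pmatrix}0&\varrho^{-1}-1\\\varrho-1&0\end{pmatrix}.
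\end{gather*}
It is holomorphic in $c$, and $\mathbf y_1(0)\neq0$ by assumption. Suppose that $\alpha\le1$ and that $\alpha h(c)/\sigma$ is bounded. Then $\alpha\int\br s|\mathsf N|\dd s$ is bounded, and so is $\mathbf y$ by Gronwall's lemma. Since $|e^{-s\mathsf M}-\mathrm{Id}|\le2s$, the exponential can be replaced by the identity at the cost of an error $O(\alpha)$. This gives first $\mathbf y_2=1+O(\alpha)$, and then
\begin{equation}\label{disp}
\mathbf y_1(0)=1+\alpha(U_\infty-c)^2m'(c)+O(\alpha).
\end{equation}

We now look for points where $m'$ is large and almost negative. Let $\vartheta(c)=\varepsilon-|c-c_0|$. For large $j$, let $c_j$, with imaginary part $\sigma_j$, maximize $\sigma^{1/4}h\vartheta$ on $\{\vartheta\ge0,\ \sigma\ge1/j\}$. As $|U-c_0|\ls|Y-Y_0|^2$, we have $h(c_0+i\sigma)\gtrsim\sigma^{-1/2}$ for small $\sigma$. So the maximum tends to infinity. Since $h\le Y_1/\sigma$, it follows that
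\[
\sigma_j\to0,\qquad\sigma_j/\vartheta(c_j)\to0,\qquad h(c_j)\to\infty .
\]
At $c_j$, the horizontal derivative of $\log(\sigma^{1/4}h\vartheta)$ vanishes and the vertical one is nonpositive. As $m'=\pa_\sigma h+i\pa_{\Re c}h$, the functions
\[
m_j(\xi)=\frac{m(\Re c_j+\sigma_j\xi)-\Re m(c_j)}{h(c_j)}
\]
satisfy $\Im m_j'(i)\to0$ and $\limsup\Re m_j'(i)\le-\frac14$. They map the upper half-plane into itself and fix $i$. Along a subsequence they converge locally uniformly to another such map $m_\infty$, with $m_\infty'(i)=-b<0$. The derivative $m_\infty'$ is not constant, since $i-b(\xi-i)$ does not preserve the upper half-plane.

We may also assume that $c_j\to c_*\in\R$. Choose
\[
\alpha_j=\frac{\sigma_j}{b\,(U_\infty-c_*)^2h(c_j)},\qquad c=\Re c_j+\sigma_j\xi .
\]
Then $\alpha_j\to0$, and $\alpha_jh(c)/\sigma$ is bounded locally uniformly in $\xi$. By \eqref{disp}, $\mathbf y_1(0)\to1+m_\infty'(\xi)/b$ locally uniformly. The limit has an isolated zero at $\xi=i$, which contradicts Hurwitz's theorem. This proves Step 1.

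It follows that $U'>0$ until $U$ reaches $U_\infty$, if it ever does. After that $U$ is constant, since otherwise it would have an extremum with a value different from $U_\infty$.

\medskip\noindent\emph{Step 2: $U''\le0$.}
Suppose that $U''(Y_c)>0$ for some $Y_c>0$. By Step 1, $c_r=U(Y_c)\in(0,U_\infty)$, $U'(Y_c)>0$, and $Y_c$ is the only point where $U=c_r$. For $c=c_r+i\sigma$ let $q=U''/(U-c)$ and $P(Y)=-\int_Y^\infty q$. For $s\in[0,1]$ and $\alpha\ge0$, let $J$ be the solution of
\begin{equation}\label{schr}
\phi''=(\alpha^2+sq)\phi
\end{equation}
with $e^{\alpha Y}J\to1$ at infinity. Let $\phi_-$ be the solution with $\phi_-(0)=0$ and $\phi_-'(0)=1$. Put $D=J(0)$.

These objects extend continuously to $\sigma=0$. Indeed, near $Y_c$ we have $q=(U''/U')\,\pa_Y\log(U-c)$, and $U''/U'$ is Lipschitz. So $P$ converges in $L^2(\R_+)$ as $\sigma\to0$, and in the limit
\[
\Im P=-\varpi\,\mathbf 1_{\{Y<Y_c\}},\qquad\varpi=\pi U''(Y_c)/U'(Y_c)>0 .
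\]
With $\phi^{[1]}=\phi'-sP\phi$, equation \eqref{schr} is the system
\[
\phi'=sP\phi+\phi^{[1]},\qquad(\phi^{[1]})'=(\alpha^2-s^2P^2)\phi-sP\phi^{[1]},
\]
whose coefficients depend continuously on the parameters in $L^1_{\rm loc}$. On $[Y_c+1,\infty)$, $J$ is given by the usual Volterra equation with the rapidly decaying potential $sq$. Thus $D$ is continuous in $(\sigma,\alpha,s)\in[0,\infty]\times[0,\infty)\times[0,1]$. It equals $1$ when $\sigma=\infty$ or $s=0$.

At $\sigma=0$, $\phi_-$ is real on $[0,Y_c]$ and $J$ is real on $[Y_c,\infty)$. Evaluating the constant Wronskian $D=\phi_-^{[1]}J-\phi_-J^{[1]}$ at $Y_c$, we find
\begin{equation}\label{ImD}
\Im D=s\,\varpi\,\phi_-(Y_c)\,J(Y_c)\qquad(\sigma=0).
\end{equation}

Fix $\alpha_1$ so large that $|\int P\,(|\phi|^2)'|\le\frac12(\|\phi'\|^2+\alpha_1^2\|\phi\|^2)$ for all $\sigma\ge0$ and all $\phi\in H^1_0$. This is possible because $P$ is bounded in $L^2$. Consider the path $\mathcal C$ in the $(\alpha,s)$ plane made of the segments from $(\alpha_1,0)$ to $(\alpha_1,1)$ and from $(\alpha_1,1)$ to $(0,1)$. We claim that $\Im D>0$ at $\sigma=0$ along $\mathcal C$, except at its two ends.

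On the first segment, the choice of $\alpha_1$ shows that \eqref{schr} has no nonzero $H^1_0$ solution on any subinterval of $\R_+$. Hence $D\neq0$ for every $\sigma$, and $\phi_-$ and $J$ have no zero in $(0,\infty)$. At $\sigma=0$ both are therefore positive at $Y_c$.

On the second segment, let $\alpha>0$ and $\sigma=0$. Apply \eqref{eta} to $\eta=\phi_-/(c_r-U)$ on $(0,Y_c)$. The flux $(U-c_r)^2\eta'$ starts at $c_r$ and increases, so $\eta\gtrsim|Y-Y_c|^{-1}$ near $Y_c$. Thus $\phi_-(Y_c)>0$. Similarly, $\eta=J/(U-c_r)$ has flux $-\alpha^2\int_Y^\infty(U-c_r)^2\eta$ on $(Y_c,\infty)$. So $\eta$ is positive and decreasing there, the flux stays away from zero near $Y_c$, and $J(Y_c)>0$. By \eqref{ImD}, the claim is proved.

At the end point $(\alpha,s)=(0,1)$ we have $J=(U-c)/(U_\infty-c)$, so
\[
D=\frac c{c-U_\infty}.
\]
This number has negative imaginary part for $0<\sigma<\infty$ and is negative for $\sigma=0$. Together with our assumption, these facts show that $D$ does not vanish on the rectangle $[0,\infty]\times\mathcal C$. It therefore has a continuous argument there, equal to $0$ on the two sides $\sigma=\infty$ and $s=0$. At the corner $\sigma=0$, $(\alpha,s)=(0,1)$, this argument equals $\pi$ if we follow the side $\sigma=0$, and $-\pi$ if we follow the side $(\alpha,s)=(0,1)$. This contradiction proves the proposition.\qed

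\end{document}
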